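\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumitem,hyperref}
\allowdisplaybreaks
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\m}{\mathfrak m}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\title[Lifetime of quasi-stationary states]{Lifetime of quasi-stationary states for one-dimensional mean-field particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ Newtonian particles on the circle, without noise, whose initial data are sampled independently from a smooth, positive, Penrose stable homogeneous state with Gaussian tails. We prove that the system stays close to this state up to times of order $N^{2/3}$ if the interaction is smooth. For the one-dimensional Coulomb interaction without cut-off we reach $N^{2/3}(\log N)^{-4/3}$. The state need not be monotone or close to a Maxwellian. The estimates hold for the empirical measure and in relative entropy, and they show that no collisional drift of order $1/N$ is present on these time scales. The proof combines Liouville's theorem, an almost conserved modification of the log-likelihood ratio, and Landau damping on time windows of length $N^{1/4}$.
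\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$ carry its Haar probability measure $\de x$. Every probability density $f=f(v)$ is a steady state of the Vlasov equation
\begin{equation}\label{eq:vlasov}
\partial_t g+v\,\partial_x g-\Big(V'*\int_\R g\,\de v\Big)\partial_v g=0,\qquad (x,v)\in\T\times\R .
\end{equation}
We ask for how long such a state describes the particle system
\begin{equation}\label{eq:newton}
\dot x_j=v_j,\qquad \dot v_j=-\frac1N\sum_{i\neq j}V'(x_j-x_i),\qquad j=1,\dots,N,
\end{equation}
when the initial data are independent with law $f(v)\,\de x\,\de v$. The dynamics is deterministic, and randomness enters only at time zero. The two standard examples are the Hamiltonian mean-field (HMF) model $V(x)=-\cos x$, see \cite{AR}, and the sheet model of plasma physics \cite{Dawson,EF}. In the latter, $V$ is a multiple of the periodic Coulomb potential
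\[
V_{\rm C}(x)=\sum_{k\ne0}\frac{e^{ikx}}{k^2}=\frac{\pi^2}{3}-\pi|x|+\frac{x^2}{2},\qquad |x|\le\pi .
\]

Unless $f$ is a Maxwellian, the particles are expected to leave it eventually. If $f$ is stable for \eqref{eq:vlasov}, they do so very slowly, and $f$ is called a quasi-stationary state. Kinetic theory predicts relaxation on the time scale $N$ in dimension two and higher. In one dimension the corresponding Lenard--Balescu collision operator vanishes identically \cite{EF,BD}, which is known as kinetic blocking. Simulations of the HMF model gave lifetimes of about $N^{1.7}$ \cite{YBBDR}, and formal expansions lead to a three-body kinetic equation on the time scale $N^2$ \cite{FCP}.

\subsection{State of the art}
For smooth potentials, the mean-field limit theorems of Braun and Hepp \cite{BH} and Dobrushin \cite{Dob} remain informative up to times of order $\log N$. The same holds for Hauray's stability estimate for the sheet model \cite{Hauray}. Han-Kwan and Nguyen \cite{HKN} showed that this time scale cannot be improved near unstable homogeneous states. Recent results on singular forces in higher dimensions, such as \cite{DJ,HL}, concern time intervals that do not depend on $N$.

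The closest results to ours are due to Caglioti and Rousset \cite{CR1,CR2}. They proved lifetimes that are algebraic in $N$ for smooth interactions and for classes of nonlinearly stable states. For homogeneous states of the HMF model their lower bound is $N^{1/8}$. Duerinckx \cite{Duer} studied the Lenard--Balescu correction on short intermediate time scales. Duerinckx and Saint-Raymond \cite{DSR} derived it close to thermal equilibrium, for times $N^r$ with $r<1/4$.

At the level of \eqref{eq:vlasov}, Penrose's linear criterion \cite{Pen} implies nonlinear Landau damping of regular perturbations \cite{MV,FR}. These theorems do not apply to empirical measures, whose fluctuations have no regularity in $v$.

\subsection{Aim and structure of the article}
We prove the lower bound $N^{2/3}$ for the lifetime. Compared with \cite{CR1,CR2}, the exponent is larger, the only stability assumption is Penrose's condition, and the Coulomb singularity is allowed at the price of a logarithm. The bound is precise enough to exclude a collisional drift of order $1/N$ far from thermal equilibrium. It does not reach the conjectured lifetime $N^2$, or even the time scale $N$. Both remain open here.

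Section \ref{sec:main} states the result and outlines the argument. Section \ref{sec:invariant} constructs an almost conserved quantity. Section \ref{sec:proof} contains the probabilistic estimates and the proof of the theorem. Section \ref{sec:appl} specializes it to the HMF and sheet models. The appendix collects three classical results.

\section{Main result and ideas}\label{sec:main}

We write $\jb{\xi}=1+|\xi|$, and $\hat\sigma(\xi)=\int e^{-i\xi v}\sigma(\de v)$ for a finite measure $\sigma$ on $\R$. For $x\in\T$, $|x|$ is the distance to $0$.

\begin{assumption}\label{ass:V}
$V=\gamma V_{\rm C}+W$, where $\gamma\in\R$ and $W\in C^\infty(\T)$ is real and even with mean zero. We write $V=\sum_{k\neq0}V_ke^{ikx}$ and set
\[
\ell=1\quad\text{if }\gamma=0,\qquad \ell=\log N\quad\text{if }\gamma\ne0 .
\]
\end{assumption}

\begin{assumption}\label{ass:f}
The probability density $f=e^{-\varphi}$ on $\R$ has the following properties.
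\begin{enumerate}[label=(\roman*)]
\item \textbf{Regularity:} $\varphi''-\beta$ is a Schwartz function for some $\beta>0$.
\item \textbf{Penrose stability:} for all $k\neq0$ and all $z$ with $\operatorname{Re}z\ge0$,
\[
1+V_k\int_0^\infty e^{-z\eta}\,\eta\hat f(\eta)\,\de\eta\neq0 .
\]
\end{enumerate}
\end{assumption}

Condition (i) holds for every smooth positive density that is Gaussian outside a compact set. It also holds for finite mixtures of Gaussians with a common variance, and for the Lynden-Bell densities proportional to $(1+e^{\beta v^2/2-\alpha})^{-1}$. It implies that $f$ is a Schwartz function and that $f\le Ce^{-\beta v^2/4}$.

We put $V'(0)=0$. The vector field in \eqref{eq:newton} is divergence free, locally of bounded variation, and grows at most linearly. By \cite{Amb} it has a unique flow, defined for almost every initial datum, which preserves Lebesgue measure. For $\gamma=0$ this is the classical flow. Let $\QQ=(f(v)\,\de x\,\de v)^{\otimes N}$ be the initial law. Let $F_N(t)$ be the density of the configuration $Z(t)=(x_j(t),v_j(t))_{j\le N}$, and $F_{N,n}(t)$ its $n$-particle marginal. The Fourier transform of the fluctuation of the empirical measure is
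\[
\hat\nu(t,k,\xi)=\frac1N\sum_{j=1}^Ne^{-ikx_j(t)-i\xi v_j(t)}-\delta_{k0}\hat f(\xi),\qquad k\in\Z,\ \xi\in\R .
\]
The relative entropy is $\mathcal H(F|F')=\int F\log(F/F')$.

\begin{theorem}[Lifetime of Penrose stable states]\label{thm:main}
Let Assumptions \ref{ass:V} and \ref{ass:f} hold. There are $c,C>0$ and $N_0$, depending only on $V$ and $f$, such that the following holds for $N\ge N_0$ and
\[
T_N=c\,N^{2/3}\ell^{-4/3}.
\]
\begin{enumerate}[label=(\roman*)]
\item Let $C\log N\le a\le cN^{1/6}\ell^{-1/3}$. With probability at least $1-e^{-a/2}$, for all $t\in[0,T_N]$, $k\in\Z$ and $\xi\in\R$,
\begin{equation}\label{eq:main}
|\hat\nu(t,k,\xi)|\le \frac{C(1+|k|+|\xi|)}{\sqrt N}\Big(a+\frac{\ell\,t}{\sqrt N}\Big)^{1/2}.
\end{equation}
\item For all $t\in[0,T_N]$ and $1\le n\le N$,
\[
\mathcal H\big(F_N(t)\,|\,f^{\otimes N}\big)\le C\Big(\log N+\frac{\ell\,t}{\sqrt N}\Big),\qquad
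\|F_{N,n}(t)-f^{\otimes n}\|_{L^1}^2\le \frac{Cn}{N}\Big(\log N+\frac{\ell\,t}{\sqrt N}\Big).
\]
\end{enumerate}
\end{theorem}

\subsection{Discussion of the time scale}
Take $a$ of order $\log N$. Up to time $\sqrt N$, the bound \eqref{eq:main} is within a factor $\sqrt{\log N}$ of the sampling error at time zero. At time $T_N$ it is $O(N^{-5/12})$.

A collision term of order $1/N$ would move the velocity distribution by an amount of order $t/N$. For $\sqrt N\log N\ll t\le T_N$, estimate \eqref{eq:main} gives
\[
\hat\nu(t,0,\xi)=o(t/N)
\]
with probability tending to one. This is a rigorous form of kinetic blocking on these time scales. The exponent $2/3$ comes from the method, and we do not expect it to be sharp.

\begin{remark}[Other initial laws]
Part (i) is a statement about a set of initial data. It therefore holds, with probability at least $1-e^{-a/4}$, for every initial law whose density with respect to $\QQ$ is at most $e^{a/4}$.
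\end{remark}

\subsection{Main idea of the proof of Theorem \ref{thm:main}}
Define
\[
\Lambda(t)=\sum_{j=1}^N\big(\varphi(v_j(t))-\varphi(v_j(0))\big).
\]
Since the flow preserves Lebesgue measure, $F_N(t,Z(t))=e^{\Lambda(t)}f^{\otimes N}(Z(t))$. Thus $\Lambda$ is the log-likelihood ratio along the trajectory. For every measurable $g\ge0$,
\begin{equation}\label{eq:liouville}
\EE\big[e^{-\Lambda(t)}g(Z(t))\big]=\int g\,\de\QQ,\qquad\text{and}\qquad \mathcal H\big(F_N(t)|f^{\otimes N}\big)=\EE\Lambda(t).
\end{equation}
Put $Y=\sqrt N\hat\nu$. Ignoring logarithms, the argument has three steps.
\begin{enumerate}
\item The derivative of $\Lambda$ is quadratic in $Y$, and hence of order one. In one dimension it can be cancelled by the derivative of a correction $\mathcal K$. The main remaining term in the derivative of $\Lambda+\mathcal K$ is $N^{-1/2}$ times a cubic expression in $Y$. All three factors have non-zero spatial frequency.
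\item By \eqref{eq:liouville}, the configuration at time $t$ obeys concentration estimates of an independent sample, at the deviation level $\Lambda(t)$. In particular, the $L^3$ norm of $Y(t,k,\cdot)$ over a frequency interval of length $\tau$ is $O(\tau^{1/3}+\Lambda^{1/2})$.
\item Free transport turns the velocity frequency into time. On a time window of length $\tau\ll N^{1/4}$, Penrose's condition turns the previous bound into $\int|Y|^3\de t=O(\tau)$ for each non-zero spatial frequency, as long as $\Lambda\le\tau^{2/3}$.
\end{enumerate}
Consequently $\Lambda+\mathcal K$ grows at average rate $O(N^{-1/2})$ until $\Lambda$ reaches $\tau^{2/3}\approx N^{1/6}$. This takes a time of order at least $N^{2/3}$.

Several ingredients have precedents. Relative entropy with respect to the product law is the method of Jabin and Wang \cite{JW}, and likelihood ratios are studied in \cite{DJ}. For first-order systems with noise, \cite{CHH} closes the entropy estimate by a time-integrated bound on the smoothed empirical measure. Modifying the logarithm of a density by a normal form is familiar from the work of Tzvetkov on quasi-invariant measures \cite{Tz}. The quadratic part of $\mathcal K$ corresponds to the stationary pair correlation of Lenard--Balescu theory. Step 3 uses the usual Volterra equation of Landau damping \cite{MV,FR}.

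\section{Truncated interaction and an almost conserved quantity}\label{sec:invariant}

From now on $N$ is large, and $C$ denotes constants that depend only on $V$ and $f$. Identities involving time derivatives hold for almost every time.

Fix an even $\chi\in C^\infty(\R;[0,1])$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Set
\[
L=N^6,\qquad U_k=\chi(k/L)V_k,\qquad U(x)=\sum_{k\ne0}U_ke^{ikx},\qquad
\kappa_k^\pm(\eta)=U_k\,\eta\hat f(\pm\eta)\quad(\eta>0).
\]
The potential $U$ is only a tool in the proof. The dynamics is still \eqref{eq:newton}.

\begin{lemma}[Truncation]\label{lem:trunc}
We have $|U_k|\le Ck^{-2}$, $\sum_k|kU_k|\le C\ell$, and
\begin{equation}\label{eq:rem}
|V'(x)-U'(x)|\le C(1+L|x|)^{-2}+C/L .
\end{equation}
Moreover, there are $r_k^\pm\in L^1(0,\infty)$ with $r_k^\pm+\kappa_k^\pm*r_k^\pm=\kappa_k^\pm$ and $\|r_k^\pm\|_{L^1}\le C$.
\end{lemma}

\begin{proof}
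The first two bounds follow from Assumption \ref{ass:V}. Let $\psi$ be the Schwartz function with $\hat\psi=\chi$, so that $U'(x)=\int_\R\psi(y)V'(x-y/L)\,\de y$. The function $V'$ is bounded, and it is Lipschitz apart from a jump at $0$. Hence
\[
|V'(x-y/L)-V'(x)|\le C|y|/L+C\,\mathbf 1_{\{|y|\ge L|x|\}},
\]
which gives \eqref{eq:rem}.

There is $k_0$ such that $\|\kappa_k^\pm\|_{L^1}\le1/2$ for $|k|\ge k_0$. For these $k$, the Neumann series gives $r_k^\pm$. For the finitely many other $k$ we have $U_k=V_k$, and Lemma \ref{lem:PW} gives $r_k^+$. Finally, $r_k^-=\overline{r_k^+}$.
\end{proof}

We split the force as $\dot v_j=E(x_j)+e_j$, where
\[
E(x)=-\frac1N\sum_iU'(x-x_i),\qquad e_j=-\frac1N\sum_{i\ne j}(V'-U')(x_j-x_i).
\]
By \eqref{eq:rem},
\begin{equation}\label{eq:e}
\mathsf e:=\frac1N\sum_j|e_j|\le \frac{CP}{N^2}+\frac{C}{N^6},\qquad\text{where}\quad P:=\sum_{i\ne j}(1+L|x_i-x_j|)^{-2}.
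\end{equation}
Introduce the following measures on $\R$:
\[
h_k=\frac1N\sum_je^{-ikx_j}\delta_{v_j},\qquad \varepsilon_k=\frac1N\sum_je_j\,e^{-ikx_j}\delta_{v_j},\qquad \nu_0=h_0-f .
\]
Let $\rho_k=h_k(\R)$. Then $E=\sum_{m\neq0}E_me^{imx}$ with $E_m=-imU_m\rho_m$. Also $\hat h_k=\hat\nu(k,\cdot)$ for $k\neq0$, and $|\hat\varepsilon_k|\le\mathsf e$. For smooth $g$, system \eqref{eq:newton} gives
\begin{equation}\label{eq:hk}
\frac{\de}{\de t}\int g\,\de h_k=-ik\int vg\,\de h_k+\sum_{m\ne0}E_m\int g'\,\de h_{k-m}+\int g'\,\de\varepsilon_k .
\end{equation}
Taking $g=e^{-i\xi v}$, we find for $Y=\sqrt N\hat\nu$
\begin{equation}\label{eq:Y}
\begin{split}
(\partial_t-k\partial_\xi)Y(k,\xi)={}&-kU_k\,\xi\hat f(\xi)\,Y(k,0)\\
&-\frac{\xi}{\sqrt N}\sum_{m\neq0}mU_m\,Y(m,0)Y(k-m,\xi)-i\xi\sqrt N\hat\varepsilon_k(\xi).
\end{split}
\end{equation}

Let $\mathcal A$ be the space of functions $u:\R\to\mathbb C$, modulo constants, such that
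\[
u'(v)=\int e^{-i\zeta v}\,\m_u(\de\zeta),\qquad \|u\|_s:=\int\jb\zeta^s|\m_u|(\de\zeta)<\infty\quad\text{for all }s\geq 0,
\]
for a complex measure $\m_u$. Assumption \ref{ass:f}(i) gives $\varphi'\in\mathcal A$. The divided difference of $u\in\mathcal A$ is the smooth symmetric kernel
\begin{equation}\label{eq:b}
b_u(v,w)=\frac{u(v)-u(w)}{v-w}=\int\!\!\int_0^1e^{-i\theta\zeta v-i(1-\theta)\zeta w}\,\de\theta\,\m_u(\de\zeta).
\end{equation}
Its regularity on the diagonal is what makes one dimension special. Set
\[
S_\sigma u(w)=\int\partial_vb_u(v,w)\,\sigma(\de v),\qquad |\sigma|_j=\sup_\eta\frac{|\hat\sigma(\eta)|}{\jb\eta^{j}} .
\]
By \eqref{eq:b},
\begin{equation}\label{eq:S}
(S_\sigma u)'(w)=-\int\!\!\int_0^1\theta(1-\theta)\zeta^2\,\hat\sigma(\theta\zeta)\,e^{-i(1-\theta)\zeta w}\,\de\theta\,\m_u(\de\zeta).
\end{equation}
This formula defines $S_\sigma u\in\mathcal A$ whenever $\hat\sigma$ is continuous with polynomial growth. From \eqref{eq:b} and \eqref{eq:S},
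\begin{equation}\label{eq:bil}
\|S_\sigma u\|_s\le|\sigma|_j\|u\|_{s+j+2},\qquad
\Big|\iint\partial_v^{\,\iota}b_u\,\de\sigma\,\de\sigma'\Big|\le|\sigma|_1|\sigma'|_1\|u\|_3\quad(\iota=0,1).
\end{equation}

\begin{lemma}[Homological equation]\label{lem:hom}
The operator $\mathcal T_k=I-U_kS_f$ is invertible on $\mathcal A$, and $\|\mathcal T_k^{-1}u\|_s\le C\|u\|_s$ for all $s\geq 0$, uniformly in $k$ and $N$.
\end{lemma}

\begin{proof}
For a pair $\kappa=(\kappa^+,\kappa^-)$ in $L^1(0,\infty)$, define $\Gamma_\kappa$ on $\mathcal A$ by its action on the measures $\m_u$. It sends $\delta_0$ to $0$. For $\zeta>0$, it sends $\delta_{\pm\zeta}$ to
\[
\int_0^\zeta\frac\eta\zeta\,\kappa^\pm(\zeta-\eta)\,\delta_{\pm\eta}\,\de\eta .
\]
We extend it to all measures by integration. Since $\eta\le\zeta$, we have $\|\Gamma_\kappa u\|_s\le\max_\pm\|\kappa^\pm\|_{L^1}\|u\|_s$. Fubini's theorem gives $\Gamma_\kappa\Gamma_{\kappa'}=\Gamma_{\kappa*\kappa'}$. The substitution $\eta=(1-\theta)|\zeta|$ in \eqref{eq:S} shows that $\mathcal T_k=I+\Gamma_{\kappa_k}$. By Lemma \ref{lem:trunc}, its inverse is $I-\Gamma_{r_k}$.
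\end{proof}

For $k>0$ define
\[
p_k=\mathcal T_k^{-1}\varphi',\qquad q_k[\sigma]=U_k\mathcal T_k^{-1}S_\sigma p_k,\qquad
\mathcal B_k[u]=\iint b_u(v,w)\,h_k(\de v)\,h_{-k}(\de w).
\]
By Lemma \ref{lem:hom} and \eqref{eq:bil},
\begin{equation}\label{eq:pq}
\|p_k\|_s\le C_s,\qquad \|q_k[\sigma]\|_s\le C_s|\sigma|_2 .
\end{equation}
The correction to $\Lambda$ is
\[
\mathcal K=N\sum_{k>0}U_k\,\mathcal B_k\big[p_k+q_k[\nu_0]\big].
\]

For $k\ne0$, let $\pi_k$ be the image of $\jb\zeta\,|\m_{p_{|k|}}|(\de\zeta)\,\de\theta$ on $\R\times[0,1]$ under the map $(\zeta,\theta)\mapsto(\theta\zeta,(1-\theta)\zeta)$. By \eqref{eq:pq}, each moment of $\pi_k$ is bounded uniformly in $k$ and $N$. We will use the quantities
\begin{align*}
G&=\sum_{k\ne0}|U_k|\int|Y(k,\xi)\,Y(-k,\xi')|\,\pi_k(\de\xi,\de\xi'),\\
R&=\sum_{k\ne0}\ \sum_{m\notin\{0,k\}}|U_k|\,|mU_m|\int|Y(m,0)\,Y(k-m,\xi)\,Y(-k,\xi')|\,\pi_k(\de\xi,\de\xi'),\\
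M&=\max_{|k|\le6L}\,\sup_\xi\frac{|Y(k,\xi)|}{\jb\xi},\qquad \bar v=\max_j|v_j| .
\end{align*}
Only spatial frequencies in $[-4L,4L]\setminus\{0\}$ occur in $G$ and $R$.

\begin{lemma}[Almost conservation]\label{lem:cons}
Along every trajectory of \eqref{eq:newton},
\[
|\mathcal K|\le G+\frac{CM^3}{\sqrt N},\qquad
\Big|\frac{\de}{\de t}(\Lambda+\mathcal K)\Big|\le\frac{R}{\sqrt N}+\frac{C\ell M^4}{N}+CN\mathsf e\,(1+\bar v).
\]
\end{lemma}

\begin{proof}
Put $\varrho=M/\sqrt N\le2$, so that $|\nu_0|_1\le\varrho$ and $|h_k|_1\le\varrho$ for $0<|k|\le 6L$. The first bound follows from \eqref{eq:b}, \eqref{eq:bil} and \eqref{eq:pq}.

For the second bound, define
\begin{align*}
\mathcal D_k[u]&=ikU_k\Big(\rho_{-k}\int u\,\de h_k-\rho_k\int u\,\de h_{-k}\Big),\\
\mathcal C_k[u]&=\sum_{m\notin\{0,k\}}E_m\iint\partial_vb_u(v,w)\,h_{k-m}(\de v)\,h_{-k}(\de w),\\
\mathcal E_k[u]&=\iint\partial_vb_u(v,w)\,\varepsilon_k(\de v)\,h_{-k}(\de w).
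\end{align*}
Note that $\mathcal D_k$ vanishes on constants. Equation \eqref{eq:hk} with $k=0$ gives
\begin{equation}\label{eq:dLambda}
\frac1N\frac{\de\Lambda}{\de t}=\sum_{k>0}\mathcal D_k[\varphi']+\int\varphi'\,\de\varepsilon_0 .
\end{equation}

Next fix $u\in\mathcal A$ and differentiate $U_k\mathcal B_k[u]$, applying \eqref{eq:hk} to each of the two measures. Since $(v-w)b_u=u(v)-u(w)$, the transport terms add up to $-\mathcal D_k[u]$. The term $m=k$ in the derivative of $h_k$ and the term $m=-k$ in the derivative of $h_{-k}$ add up to $\mathcal D_k[U_kS_{h_0}u]$. Using the symmetry of $b_u$ for the other terms, we obtain
\begin{equation}\label{eq:dB}
\frac{\de}{\de t}U_k\mathcal B_k[u]=-\mathcal D_k\big[u-U_kS_{h_0}u\big]+U_k\big(\mathcal C_k+\mathcal C_{-k}+\mathcal E_k+\mathcal E_{-k}\big)[u].
\end{equation}
Write $q_k=q_k[\nu_0]$ and $u_k=p_k+q_k$. As $h_0=f+\nu_0$, we have modulo constants
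\[
u_k-U_kS_{h_0}u_k=\mathcal T_kp_k+\big(\mathcal T_kq_k-U_kS_{\nu_0}p_k\big)-U_kS_{\nu_0}q_k=\varphi'-U_kS_{\nu_0}q_k .
\]
Hence the terms $\mathcal D_k[\varphi']$ in \eqref{eq:dLambda} and \eqref{eq:dB} cancel. Taking into account that $q_k$ depends on time, we arrive at
\begin{align*}
\frac1N\frac{\de}{\de t}(\Lambda+\mathcal K)={}&\sum_{k>0}U_k(\mathcal C_k+\mathcal C_{-k})[p_k]+\int\varphi'\,\de\varepsilon_0\\
&+\sum_{k>0}U_k\Big(\mathcal D_k[S_{\nu_0}q_k]+(\mathcal C_k+\mathcal C_{-k})[q_k]+\mathcal B_k\big[q_k[\partial_t\nu_0]\big]+(\mathcal E_k+\mathcal E_{-k})[u_k]\Big).
\end{align*}
By \eqref{eq:b}, the first sum is at most $N^{-3/2}R$ in modulus. The integral is at most $C\mathsf e(1+\bar v)$.

It remains to estimate the second line. Equation \eqref{eq:Y} with $k=0$ gives $|\partial_t\nu_0|_2\le C(\ell\varrho^2+\mathsf e)$. Also $\sum_m|E_m|\le C\ell\varrho$. By \eqref{eq:bil} and \eqref{eq:pq}, the four terms in the bracket are bounded by
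\[
C|kU_k|\varrho^4,\qquad C\ell\varrho^4,\qquad C\varrho^2(\ell\varrho^2+\mathsf e),\qquad C\mathsf e,
\]
respectively. Since $|U_k|\le Ck^{-2}$, the second line is at most $C(\ell\varrho^4+\mathsf e)$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

Let $1\le\tau\le N^{1/4}$. All constants in this section are independent of $\tau$, until $\tau$ is fixed in the final step. For $i\in\Z$ put $I_i=[i\tau,(i+1)\tau]$. For $p\in\{3,\infty\}$ define the following function of the configuration:
\[
H_p=\max_{|k|\le6L}\,\sup_{i\in\Z}\frac{\|Y(k,\cdot)\|_{L^p(I_i)}}{1+|i|}.
\]
Note that $M\le2H_\infty$. We first estimate these norms for an independent sample.

\begin{lemma}[Concentration under the product law]\label{lem:conc}
There is $C_0$ such that
\[
\Xi:=\max\Big\{H_\infty^2,\ \big(H_3-C_0\tau^{1/3}\big)_+^2,\ \bar v^2,\ P^{1/2}\Big\}
\]
satisfies $\QQ(\Xi>C\lambda)\le CN^{10}e^{-\lambda}$ for $1\le\lambda\le\sqrt N$.
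\end{lemma}

\begin{proof}
The Gaussian tail of $f$ gives $\QQ(\bar v^2>C\lambda)\le CNe^{-\lambda}$. Since $|Y|\le2\sqrt N$, the indices $|i|>N$ contribute at most $\tau^{1/p}$ to $H_p$. We may therefore restrict to $|i|\le N$.

\emph{The bound on $H_\infty$.} Hoeffding's inequality gives $\QQ(|Y(k,\xi)|>C\sqrt\lambda)\le4e^{-\lambda}$. On the event $\bar v\le N$ we have $|\partial_\xi Y|\le CN^{3/2}$. A union bound over $|k|\le6L$ and over a grid of mesh $N^{-2}$ in $|\xi|\le(N+1)\tau$ gives the claim.

\emph{The bound on $H_3$.} Fix $k$ and $i$, and let $g$ run over a countable dense subset of the unit ball of $L^{3/2}(I_i)$. Then
\[
\|Y(k,\cdot)\|_{L^3(I_i)}=\frac1{\sqrt N}\sup_g\sum_j\big(X_g(x_j,v_j)-\EE X_g\big),\qquad X_g(x,v)=\operatorname{Re}\big(e^{-ikx}\hat g(v)\big).
\]
We have $|X_g|\le\|g\|_{L^1}\le\tau^{1/3}$. By the H\"older and Hausdorff--Young inequalities,
\[
\EE X_g^2\le\|\hat g\|_{L^3}^2\|f\|_{L^3}\le C .
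\]
Moreover $\EE|Y(k,\xi)|^3\le C$, so that $\EE\|Y(k,\cdot)\|_{L^3(I_i)}\le C\tau^{1/3}$. By Lemma \ref{lem:bousquet}, with probability at least $1-e^{-\lambda}$,
\[
\|Y(k,\cdot)\|_{L^3(I_i)}\le C\big(\tau^{1/3}+\sqrt\lambda+\tau^{1/3}\lambda/\sqrt N\big)\le C_0\tau^{1/3}+C\sqrt\lambda .
\]
Now take a union bound over the $O(N^7)$ pairs $(k,i)$.

\emph{The bound on $P$.} Call an index $j$ marked if $|x_j-x_i|\le N^{-4}$ for some $i<j$. Given $x_1,\dots,x_{j-1}$, this has probability at most $N^{-3}$. With $n=\lceil\lambda\rceil$, the probability of having at least $n$ marked indices is at most $N^nN^{-3n}\le e^{-\lambda}$.

Suppose there are fewer. Unmarked particles are more than $N^{-4}$ apart, so at most two of them lie within distance $N^{-4}$ of a given point. Thus at most $n(n+2)$ pairs $i<j$ satisfy $|x_i-x_j|\le N^{-4}$. All other pairs together contribute at most $N^{-2}$ to $P$. Hence $P\le C\lambda^2$.
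\end{proof}

Liouville's theorem transfers these bounds to the whole trajectory. We write
\[
\Lambda_a(t)=\max\{\Lambda(t),0\}+a .
\]

\begin{lemma}[Concentration along the flow]\label{lem:flow}
Let $50\log N\le a\le N^{1/4}$. With probability at least $1-e^{-a/2}$,
\begin{equation}\label{eq:good}
\Xi(t)\le C\Lambda_a(t)\qquad\text{for all }t\in[0,N]\text{ with }\Lambda(t)\le N^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
We may discard the event $\bar v(0)>N$, whose probability is at most $e^{-N}$. Since the forces are bounded, $\bar v(t)\le CN$ on $[0,N]$. Consequently
\[
|\partial_tY(k,\xi)|\le C\sqrt N\,(N|k|+|\xi|).
\]
The functions $\Lambda$, $\bar v$, $P$, $H_3$ and $H_\infty$ are then Lipschitz on $[0,N]$ with constant $N^{10}$.

Let $t'\in[0,N]\cap N^{-10}\Z$, and let $0\le n\le N^{1/4}+2$ be an integer. By \eqref{eq:liouville} and Lemma \ref{lem:conc},
\[
\PP\big(\Lambda(t')\le n,\ \Xi(t')>C(n+a)\big)\le e^{n}\,\QQ\big(\Xi>C(n+a)\big)\le CN^{10}e^{-a}.
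\]
There are at most $N^{12}$ pairs $(t',n)$, and $CN^{22}e^{-a}+e^{-N}\le e^{-a/2}$. Suppose that none of these events occurs. Given $t$ as in \eqref{eq:good}, take the nearest grid point $t'$ and $n=\lceil\max\{\Lambda(t),0\}\rceil+1$. Each of the five functions changes by at most $1$ between $t$ and $t'$, which proves \eqref{eq:good}.
\end{proof}

The last lemma is deterministic. Put
\[
y(t)=\sum_{m\ne0}|mU_m|\,|Y(t,m,0)| .
\]

\begin{lemma}[Landau damping on a window]\label{lem:landau}
Let $I=[t_1,t_1+\sigma]$ with $\sigma\le\tau$, and assume that $\mathsf e\le1/N$ on $I$. Let $0<|k|\le4L$, $\xi\in\R$, $p\in\{3,\infty\}$, and set $\omega=\jb\xi+|k|\sigma/\tau$. Then
\begin{equation}\label{eq:landau}
\|Y(\cdot,k,\xi)\|_{L^p(I)}\le \frac{C\omega^3}{|k|^{1/p}}\Big(H_p(t_1)+\tau^{1/p}+\frac{\tau}{\sqrt N}\,\sup_IH_p\int_Iy\,\de t\Big).
\end{equation}
\end{lemma}

\begin{proof}
Shift time so that $t_1=0$, and write $\xi_{t,s}=\xi+k(t-s)$. Integrating \eqref{eq:Y} along its characteristics gives
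\begin{equation}\label{eq:duhamel}
Y(t,k,\xi)=\Theta(t,\xi)-\int_0^tkU_k\,\xi_{t,s}\hat f(\xi_{t,s})\,Y(s,k,0)\,\de s,
\end{equation}
where
\[
\Theta(t,\xi)=Y(0,k,\xi_{t,0})-\int_0^t\xi_{t,s}\Big(\frac1{\sqrt N}\sum_{m\neq0}mU_m\,Y(s,m,0)Y(s,k-m,\xi_{t,s})+i\sqrt N\hat\varepsilon_k(s,\xi_{t,s})\Big)\de s .
\]
For $\xi=0$, equation \eqref{eq:duhamel} is a Volterra equation with kernel $|k|\kappa_k^\pm(|k|t)$, where $\pm$ is the sign of $k$. Its resolvent is $|k|r_k^\pm(|k|t)$. Lemma \ref{lem:trunc} and Young's inequality therefore give
\[
\|Y(\cdot,k,0)\|_{L^p(I)}\le C\|\Theta(\cdot,0)\|_{L^p(I)} .
\]
For general $\xi$, the convolution kernel in \eqref{eq:duhamel} has $L^1$ norm at most $|U_k|\int|\eta\hat f(\eta)|\,\de\eta\le C$. It thus suffices to bound $\|\Theta(\cdot,\xi)\|_{L^p(I)}$ by the right-hand side of \eqref{eq:landau}.

We have $|\xi_{t,s}|\le\omega\tau$. For fixed $s$ and $|k'|\le6L$, a change of variables gives
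\[
\|Y(s,k',\xi_{\cdot,s})\|_{L^p(s,\sigma)}\le|k|^{-1/p}\|Y(s,k',\cdot)\|_{L^p(-\omega\tau,\omega\tau)}\le C\omega^2|k|^{-1/p}H_p(s).
\]
With $s=0$ and $k'=k$, this bounds the first term of $\Theta$. With $k'=k-m$ and Minkowski's inequality, it bounds the quadratic term. The last term is at most $\omega\tau^2\sqrt N\sup_I\mathsf e\le\omega$ pointwise. Its $L^p(I)$ norm is at most $\omega\sigma^{1/p}\le\omega^2(\tau/|k|)^{1/p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set
\[
\tau=\delta N^{1/4}\ell^{-1/2},\qquad A(t)=a+\ell t/\sqrt N,
\]
where $\delta\in(0,1)$ is fixed in Step 3. Until then, the constants $C$ do not depend on $\delta$. We take $c\le\delta^{2/3}/2$, so that $a\le\tau^{2/3}/2$. We work on the event \eqref{eq:good} and define
\[
t_*=\sup\big\{t\in[0,T_N]:\ \Lambda_a\le\tau^{2/3}\text{ on }[0,t]\big\}.
\]
On $[0,t_*]$, \eqref{eq:good} and \eqref{eq:e} give
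\begin{equation}\label{eq:boot}
H_3\le C\tau^{1/3},\qquad M^2+H_\infty^2+\bar v^2\le C\Lambda_a\le CN^{1/6},\qquad \mathsf e\le CN^{-5/3}.
\end{equation}
In particular, Lemma \ref{lem:landau} applies on this interval.

\smallskip
\emph{Step 1: time-integrated bounds.} Let $J\subset[0,t_*]$ be an interval of length at most $\tau$, and let $0<|k|\le4L$. Divide $J$ into $|k|$ intervals of equal length. On each of them, \eqref{eq:landau} holds with $p=3$ and $\omega\le2\jb\xi$. Summing the third powers cancels the factor $|k|^{-1}$, and we get
\[
\|Y(\cdot,k,\xi)\|_{L^3(J)}\le C\jb\xi^3\tau^{1/3}\Big(1+\frac\tau{\sqrt N}\int_Jy\,\de t\Big).
\]
Taking $\xi=0$ and using H\"older's inequality,
\[
\int_Jy\,\de t\le C\ell\tau\Big(1+\frac\tau{\sqrt N}\int_Jy\,\de t\Big)=C\ell\tau+C\delta^2\int_Jy\,\de t .
\]
For small $\delta$ the last term can be absorbed. Thus
\begin{equation}\label{eq:window}
\frac\tau{\sqrt N}\int_Jy\,\de t\le C\delta^2,\qquad \|Y(\cdot,k,\xi)\|_{L^3(J)}\le C\jb\xi^3\tau^{1/3}.
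\end{equation}
H\"older's inequality and the moment bounds for $\pi_k$ now yield
\begin{equation}\label{eq:GR}
\int_JR\,\de t\le C\ell\tau,\qquad \int_JG\,\de t\le C\tau .
\end{equation}

\smallskip
\emph{Step 2: growth of $\Lambda+\mathcal K$.} By \eqref{eq:boot}, the error terms in Lemma \ref{lem:cons} satisfy
\[
\frac{M^3}{\sqrt N}\le C,\qquad \frac{\ell M^4}{N}+N\mathsf e\,(1+\bar v)\le C\big(\ell N^{-2/3}+N^{-7/12}\big)\le\frac{C\ell}{\sqrt N}.
\]
Cover $[0,t]$ by at most $1+t/\tau$ windows and apply \eqref{eq:GR}. This gives
\[
|\Lambda(t)+\mathcal K(t)-\mathcal K(0)|\le C\ell(t+\tau)/\sqrt N,\qquad t\le t_* .
\]
Since $\Lambda(0)=0$, we have $|\mathcal K(0)|\le CM(0)^2+C\le Ca$. Also $\ell\tau\le\sqrt N$. Therefore
\begin{equation}\label{eq:LG}
\Lambda_a(t)\le CA(t)+G(t),\qquad t\le t_* .
\end{equation}

\smallskip
\emph{Step 3: removal of $G$.} Fix $t\le t_*$. We claim that there is $t_1\in[0,t]$ with
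\[
t-t_1\le\tau,\qquad \Lambda_a(t_1)\le CA(t).
\]
If $t\le\tau$, take $t_1=0$. Otherwise, \eqref{eq:GR} provides $t_1\in[t-\tau,t]$ with $G(t_1)\le C$, and \eqref{eq:LG} applies.

Let $I=[t_1,t]$ and $\Lambda^*=\sup_I\Lambda_a$, and let $K\ge1$. For $0<|k|\le K$, use \eqref{eq:landau} with $p=\infty$, together with \eqref{eq:boot} and \eqref{eq:window}. This gives
\[
\sup_{s\in I}|Y(s,k,\xi)|\le CK^3\jb\xi^3\big(\sqrt{A(t)}+\delta^2\sqrt{\Lambda^*}\big).
\]
For $K<|k|\le2L$, use $|Y(s,k,\xi)|\le C\jb\xi\sqrt{\Lambda^*}$ from \eqref{eq:boot}. As $\sum_{|k|>K}|U_k|\le C/K$, inequality \eqref{eq:LG} implies
\[
\Lambda^*\le CA(t)+\sup_IG\le CK^6A(t)+C\big(K^6\delta^4+K^{-1}\big)\Lambda^* .
\]
Choose first $K$ and then $\delta$ so that the coefficient of $\Lambda^*$ on the right is at most $1/2$. We obtain
\begin{equation}\label{eq:final}
\Lambda_a(t)\le C_1A(t),\qquad t\le t_*,
\end{equation}
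with $C_1$ depending only on $V$ and $f$.

\smallskip
\emph{Step 4: conclusion.} We have
\[
A(T_N)\le2cN^{1/6}\ell^{-1/3}=2c\,\delta^{-2/3}\tau^{2/3}.
\]
If $c\le\delta^{2/3}/(4C_1)$, then \eqref{eq:final} gives $\Lambda_a\le\tau^{2/3}/2$ on $[0,t_*]$. By continuity of $\Lambda$, it follows that $t_*=T_N$. For $|k|\le6L$, estimate \eqref{eq:main} follows from \eqref{eq:boot} and \eqref{eq:final}. For $|k|>6L$, it follows from $|\hat\nu|\le2$. This proves (i).

For (ii), take $a=50\log N$. The forces are bounded and $|\varphi'(v)|\le C\jb v$, so
\[
|\Lambda(t)|\le Ct\sum_j\big(1+t+|v_j(0)|\big).
\]
Hence $\EE\Lambda(t)^2\le N^6$ for $t\le T_N$. The exceptional event has probability at most $N^{-25}$, so it contributes at most $1$ to $\EE\Lambda(t)$ by the Cauchy--Schwarz inequality. The entropy bound now follows from \eqref{eq:liouville} and \eqref{eq:final}. Lemma \ref{lem:ckp} gives the bound on the marginals.
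\end{proof}

\section{Application to the HMF and sheet models}\label{sec:appl}

For even states with a single maximum, Assumption \ref{ass:f}(ii) follows from an explicit inequality. Let $f$ satisfy Assumption \ref{ass:f}(i), be even, and satisfy $vf'(v)<0$ for $v\neq0$. Set
\[
\beta_f=-\int_\R\frac{f'(v)}{v}\,\de v>0 .
\]

\begin{corollary}\label{cor}
For such $f$ and large $N$, the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item Let $V=-\cos x$ and $\beta_f<2$. With probability at least $1-\exp(-cN^{1/6})$, the magnetization and the velocity distribution satisfy
\[
\Big|\frac1N\sum_je^{ix_j(t)}\Big|+\sup_{\xi}\frac{|\hat\nu(t,0,\xi)|}{\jb\xi}\le CN^{-5/12}\qquad\text{for all }0\le t\le cN^{2/3}.
\]
\item Let $V=\gamma V_{\rm C}$ with $\gamma\ne0$ and $1+\gamma\beta_f>0$. This includes every repulsive sheet model. Then
\[
\|F_{N,n}(t)-f^{\otimes n}\|_{L^1}\le C\sqrt n\,N^{-5/12}\qquad\text{for all }0\le t\le cN^{2/3}(\log N)^{-4/3}.
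\]
\end{enumerate}
\end{corollary}

\begin{proof}
We recall Penrose's argument \cite{Pen}. For $\operatorname{Re}z>0$, the function in Assumption \ref{ass:f}(ii) equals
\[
1-V_k\int_\R\frac{f'(v)}{v-iz}\,\de v .
\]
It is continuous up to the imaginary axis and tends to $1$ at infinity. Suppose that $V_k\ne0$. At $z=i\eta$ with $\eta\in\R$, its imaginary part is a non-zero multiple of $f'(-\eta)$, which vanishes only at $\eta=0$. There the function equals $1+V_k\beta_f$. If this number is positive, the boundary values avoid $(-\infty,0]$, and the argument principle excludes zeros.

In both cases of the corollary, $1+V_k\beta_f>0$ for all $k\neq0$. The claims follow from Theorem \ref{thm:main}, with $a=cN^{1/6}$ in case (i).
\end{proof}

\appendix
\section{Useful results}

The first result is the half-line Paley--Wiener theorem.

\begin{lemma}[{\cite[Chapter 2, Theorem 4.1]{GLS}}]\label{lem:PW}
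Let $\kappa\in L^1(0,\infty)$ satisfy $1+\int_0^\infty e^{-z\eta}\kappa(\eta)\,\de\eta\ne0$ for $\operatorname{Re}z\ge0$. Then there is $r\in L^1(0,\infty)$ with $r+\kappa*r=\kappa$. The locally integrable solution of $g+\kappa*g=\Theta$ is $g=\Theta-r*\Theta$.
\end{lemma}

The second is a standard consequence of Bousquet's version of Talagrand's inequality.

\begin{lemma}[\cite{Bou}]\label{lem:bousquet}
Let $z_1,\dots,z_N$ be independent and identically distributed. Let $(X_g)$ be a countable family of real functions with $|X_g|\le b$ and $\EE X_g(z_1)^2\le s^2$. Set $S=\sup_g\sum_j\big(X_g(z_j)-\EE X_g(z_1)\big)$. There is a universal constant $C$ such that, for all $\lambda>0$,
\[
\PP\big(S>2\EE S+Cs\sqrt{N\lambda}+Cb\lambda\big)\le e^{-\lambda}.
\]
\end{lemma}

The last one combines the Csisz\'ar--Kullback--Pinsker inequality with the superadditivity of the relative entropy. See for instance \cite[Appendix A]{CHH}.

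\begin{lemma}\label{lem:ckp}
Let $F_N$ be a symmetric $N$-particle probability density and $g$ a one-particle probability density. Then, for $1\le n\le N$,
\[
\|F_{N,n}-g^{\otimes n}\|_{L^1}^2\le2\mathcal H(F_{N,n}|g^{\otimes n})\le\frac{4n}{N}\mathcal H(F_N|g^{\otimes N}).
\]
\end{lemma}

\begin{thebibliography}{99}

\bibitem{Amb} L.~Ambrosio. Transport equation and Cauchy problem for $BV$ vector fields. \emph{Invent. Math.} 158 (2004), 227--260.

\bibitem{AR} M.~Antoni and S.~Ruffo. Clustering and relaxation in Hamiltonian long-range dynamics. \emph{Phys. Rev. E} 52 (1995), 2361--2374.

\bibitem{BD} F.~Bouchet and T.~Dauxois. Prediction of anomalous diffusion and algebraic relaxations for long-range interacting systems, using classical statistical mechanics. \emph{Phys. Rev. E} 72 (2005), 045103.

\bibitem{Bou} O.~Bousquet. A Bennett concentration inequality and its application to suprema of empirical processes. \emph{C. R. Math. Acad. Sci. Paris} 334 (2002), 495--500.

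\bibitem{BH} W.~Braun and K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56 (1977), 101--113.

\bibitem{CR1} E.~Caglioti and F.~Rousset. Quasi-stationary states for particle systems in the mean-field limit. \emph{J. Stat. Phys.} 129 (2007), 241--263.

\bibitem{CR2} E.~Caglioti and F.~Rousset. Long time estimates in the mean field limit. \emph{Arch. Ration. Mech. Anal.} 190 (2008), 517--547.

\bibitem{CHH} L.~Chen, A.~Holzinger and X.~Huo. Quantitative convergence in relative entropy for a moderately interacting particle system on $\R^d$. arXiv preprint, 2023.

\bibitem{Dawson} J.~M.~Dawson. Thermal relaxation in a one-species, one-dimensional plasma. \emph{Phys. Fluids} 7 (1964), 419--425.

\bibitem{Dob} R.~L.~Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13 (1979), 115--123.

\bibitem{Duer} M.~Duerinckx. On the size of chaos via Glauber calculus in the classical mean-field dynamics. \emph{Comm. Math. Phys.} 382 (2021), 613--653.

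\bibitem{DJ} M.~Duerinckx and P.-E.~Jabin. Approximate Liouville flow method for mean field. arXiv:2612.40996.

\bibitem{DSR} M.~Duerinckx and L.~Saint-Raymond. Lenard--Balescu correction to mean-field theory. \emph{Probab. Math. Phys.} 2 (2021), 27--69.

\bibitem{EF} O.~C.~Eldridge and M.~Feix. Numerical experiments with a plasma model. \emph{Phys. Fluids} 6 (1963), 398--406.

\bibitem{FR} E.~Faou and F.~Rousset. Landau damping in Sobolev spaces for the Vlasov-HMF model. \emph{Arch. Ration. Mech. Anal.} 219 (2016), 887--902.

\bibitem{FCP} J.-B.~Fouvry, P.-H.~Chavanis and C.~Pichon. Kinetic theory of one-dimensional homogeneous long-range interacting systems with an arbitrary potential of interaction. \emph{Phys. Rev. E} 102 (2020), 052110.

\bibitem{GLS} G.~Gripenberg, S.-O.~Londen and O.~Staffans. \emph{Volterra Integral and Functional Equations}. Cambridge University Press, 1990.

\bibitem{HKN} D.~Han-Kwan and T.~T.~Nguyen. Instabilities in the mean field limit. \emph{J. Stat. Phys.} 162 (2016), 1639--1653.

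\bibitem{Hauray} M.~Hauray. Mean field limit for the one dimensional Vlasov--Poisson equation. \emph{S\'eminaire Laurent Schwartz}, 2012--2013.

\bibitem{HL} Z.~He and Z.~Lin. The mean-field limit for the three-dimensional Coulomb system with independent initial data. arXiv:2612.42283.

\bibitem{JW} P.-E.~Jabin and Z.~Wang. Mean field limit and propagation of chaos for Vlasov systems with bounded forces. \emph{J. Funct. Anal.} 271 (2016), 3588--3627.

\bibitem{MV} C.~Mouhot and C.~Villani. On Landau damping. \emph{Acta Math.} 207 (2011), 29--201.

\bibitem{Pen} O.~Penrose. Electrostatic instabilities of a uniform non-Maxwellian plasma. \emph{Phys. Fluids} 3 (1960), 258--265.

\bibitem{Tz} N.~Tzvetkov. Quasi-invariant Gaussian measures for one-dimensional Hamiltonian partial differential equations. \emph{Forum Math. Sigma} 3 (2015), e28.

\bibitem{YBBDR} Y.~Y.~Yamaguchi, J.~Barr\'e, F.~Bouchet, T.~Dauxois and S.~Ruffo. Stability criteria of the Vlasov equation and quasi-stationary states of the HMF model. \emph{Physica A} 337 (2004), 36--66.

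\end{thebibliography}

\end{document}
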